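\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb,mathtools}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,linktocpage]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\N}{\operatorname{N}}
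\newcommand{\PE}{\operatorname{PE}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}

\title[A uniform Kawaguchi-Silverman estimate]
{A uniform Kawaguchi-Silverman estimate on varieties with an int-amplified endomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a projective variety over $\Qb$, with arbitrary singularities, which admits an int-amplified endomorphism. Let $f$ be any surjective endomorphism of $X$ whose iterates have degrees of order $n^\ell\delta^n$ with $\delta>1$. For points $x$ of bounded degree outside an invariant closed subset of slower degree growth, we prove the uniform height estimate
$$h(x)^{1-\dim X}\lesssim h(f^n(x))/(n^\ell\delta^n)\lesssim h(x).$$
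The exponent $1-\dim X$ is optimal in every dimension at least two, and the corresponding estimate holds on every $f$-invariant closed subset. In particular, $f$ satisfies the Kawaguchi-Silverman conjecture, the small arithmetic non-density conjecture and Shibata's conjecture on ample canonical heights. Meng and Zhong \cite{MZg24} proved the first of these for $\Q$-factorial klt $X$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Unless stated otherwise, varieties are defined over $\Qb$. They are irreducible and reduced, but need not be normal. We write $a\lesssim b$ if $a\le Cb$ for a constant $C>0$, and $a\asymp b$ if $a\lesssim b\lesssim a$.

Let $f\colon X\to X$ be a surjective endomorphism of a projective variety with an ample divisor $H$. This paper compares a geometric sequence attached to $f$ with an arithmetic one.

The geometric one is the \textit{degree sequence}
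$$D_n(X)\coloneqq (f^n)^*H\cdot H^{\dim X-1}.$$
There are a real number $\delta\ge1$ and an integer $\ell\ge0$, independent of $H$, such that $D_n(X)\asymp n^\ell\delta^n$ for $n\ge 1$ (see Section \ref{subsec-deg}). The number $\delta$ is the \textit{first dynamical degree} $\delta_f$. We call $(\delta,\ell)$ the \textit{type} of $X$.

The arithmetic one is $h(f^n(x))$, where $x\in X(\Qb)$ and $h\coloneqq\max\{1,h_H\}$ for a Weil height $h_H$ of $H$. Its exponential rate
$$\alpha_f(x)\coloneqq\lim_{n\to\infty}h(f^n(x))^{1/n}$$
exists by \cite{KS16b} and is called the \textit{arithmetic degree}. We fix a number field $K$ over which $X$ and $f$ are defined. For a subset $Z\subseteq X$ and $d\ge1$, we put
$$Z(d)\coloneqq\{x\in Z(\Qb)\mid [K(x):K]\le d\}.$$

\subsection{The Kawaguchi-Silverman conjecture and its refinements}
The following three predictions are listed in increasing order of strength. They are due to Kawaguchi and Silverman \cite{KS16a}, to Matsuzawa, Meng, Shibata and Zhang \cite{MMSZ23}, and to Shibata \cite[Conjecture 1.3]{Shi19}, respectively.

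\begin{conjecture}\label{conj}
Suppose that $X$ has type $(\delta,\ell)$ with $\delta>1$, and let $d\ge1$.
\begin{enumerate}
\item (Kawaguchi-Silverman conjecture, KSC.) Every point $x$ with Zariski dense orbit satisfies $\alpha_f(x)=\delta$.
\item (Small arithmetic non-density, sAND.) The points $x\in X(d)$ with $\alpha_f(x)<\delta$ are not Zariski dense.
\item (Shibata's conjecture.) The points $x\in X(d)$ with
$$\liminf_{n\to\infty}\frac{h(f^n(x))}{n^\ell\delta^n}=0$$
lie in a proper closed subset which $f$ maps into itself.
\end{enumerate}
\end{conjecture}

Shibata states (3) for smooth $X$ and for points over a fixed number field. In place of $\ell$ he uses the least integer $\ell_f\ge 0$ such that $h(f^n(x))/(n^{\ell_f}\delta^n)$ is bounded for each $x$. We shall see that $\ell_f=\ell$ in our setting.

\begin{remark}
We list the earlier results closest to ours.
\begin{itemize}
\item[(i)] For polarized $f$, the canonical height of Call and Silverman \cite{CS93} gives all three statements.
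\item[(ii)] On abelian varieties, KSC is proved in \cite{KS16b,Sil17}. Shibata proves his conjecture for abelian varieties and smooth surfaces, among other cases \cite[Theorem 1.5]{Shi19}.
\item[(iii)] Suppose that $X$ admits an int-amplified endomorphism. Building on \cite{MZ22}, Matsuzawa and Yoshikawa \cite{MY22} prove KSC when $X$ is smooth and rationally connected, and Meng and Zhong \cite{MZg24} prove it when $X$ is $\Q$-factorial and klt. The sAND conjecture is proved in \cite{MMSZ23} when $X$ is smooth and is either simply connected or a threefold.
\item[(iv)] For general $f$, Matsuzawa \cite{Mat20} bounds $h(f^n(x))$ from above by $\delta^nh(x)$ times a polynomial in $n$. On smooth varieties, Sano \cite{San18} shows that $h(f^n(x))\asymp n^t\alpha_f(x)^n$ if $\alpha_f(x)>1$, with $t$ and the constants depending on $x$. Song, Xie and Yang \cite{SXY25} show that the arithmetic degree of a dense orbit is a ratio of two consecutive dynamical degrees.
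\end{itemize}
\end{remark}

\noindent\textbf{Difficulty.}
The proof in \cite{MZg24} runs an equivariant minimal model program and uses a structure theorem for flat logarithmic tangent sheaves. Both steps need mild singularities. Moreover, the reductions used for KSC only have to preserve $\delta$, and they concern one orbit at a time. To estimate all orbits at once, one must also preserve $\ell$, control the dependence on $x$, and treat every $f$-invariant subvariety. Such a subvariety can be very singular, and it need not admit an int-amplified endomorphism.

\subsection{Main result}
A surjective endomorphism $\I$ of a projective variety is \textit{int-amplified} if there is an ample divisor $L$ such that $\I^*L-L$ is ample. It is \textit{polarized} if $\I^*L\sim qL$ for an ample $L$ and an integer $q>1$.

We extend the notion of type to closed subsets $Z\subseteq X$ which are \textit{$f$-invariant}, that is, $f(Z)\subseteq Z$. For an $f$-periodic subvariety $P$, the type $(\delta,\ell)$ is defined by
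$$D_n(P)\coloneqq(f^n)^*H\cdot H^{\dim P-1}\cdot P\asymp n^\ell\delta^n,$$
with $D_n(P)=1$ for a point. The images $f^N(Z)$ stabilize for $N\gg0$, and the components of the stable image are periodic. The type of $Z$ is the largest of their types in the lexicographic order. The empty set has type $(1,0)$.

\begin{maintheorem}
Let $X$ be a projective variety admitting an int-amplified endomorphism, and let $f$ be any surjective endomorphism of $X$. Let $Z\subseteq X$ be an $f$-invariant closed subset, for example $Z=X$, of type $(\delta,\ell)$ with $\delta>1$. Then for every $d\ge1$ there are an $f$-invariant closed subset $Z_d\subsetneq Z$ of strictly smaller type and a constant $C>0$ such that
\begin{equation}\label{eq-main}
C^{-1}\,h(x)^{1-\dim Z}\ \le\ \frac{h(f^n(x))}{n^\ell\delta^n}\ \le\ C\,h(x)
\end{equation}
for all $n\ge1$ and all $x\in Z(d)\setminus Z_d$.
\end{maintheorem}

There is no assumption on the singularities, and $f$ may be an automorphism. The theorem is sharp in two respects. First, the exponent $1-\dim Z$ cannot be increased in any dimension at least two, even after enlarging $Z_d$ (Example \ref{ex-sharp}). Second, the middle term of \eqref{eq-main} tends to $0$ at every point of $Z_d$ (Lemma \ref{lem-upper}), so no point has been excluded unnecessarily.

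\begin{corollary}\label{cor}
Let $X$ and $f$ be as in Main Theorem.
\begin{enumerate}
\item All three parts of Conjecture \ref{conj} hold for $f$, and for the restriction of $f$ to any $f$-invariant subvariety.
\item Let $x\in X(\Qb)$ be any point, and let $(\delta,\ell)$ be the type of the Zariski closure of its orbit. Then $\alpha_f(x)=\delta$. If $\delta>1$, then $h(f^n(x))\asymp n^\ell\delta^n$.
\item For every $d$, the function $\alpha_f$ is lower semicontinuous on $X(d)$ for the topology induced by the Zariski topology of $X$.
\end{enumerate}
\end{corollary}

\subsection{Strategy: leading factors and decomposition}
By an \textit{alteration} we mean a generically finite surjective morphism from a normal projective variety. The geometric statement behind Main Theorem is that the degree growth of an invariant subvariety always comes from a polarized or an abelian factor.

\begin{theorem}[Leading factor]\label{thm-leading}
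Let $X$ be a projective variety over $\Qb$ or $\CC$ admitting an int-amplified endomorphism. Let $f$ be a surjective endomorphism of $X$, and let $Z$ be an $f$-periodic subvariety of type $(\delta,\ell)$ with $\delta>1$. After replacing $f$ by a power, there are $f$-equivariant morphisms of projective varieties
$$Z\xleftarrow{\ \sigma\ }Z'\xrightarrow{\ \tau\ }W$$
such that
\begin{enumerate}
\item $\sigma$ is an alteration, $\tau$ is surjective, and $D_n(W)\asymp D_n(Z)$;
\item $W$ is an abelian variety, or the induced endomorphism of $W$ is polarized.
\end{enumerate}
\end{theorem}

On an abelian variety we obtain \eqref{eq-main} from the geometry of numbers (Proposition \ref{prop-abelian}). Theorem \ref{thm-leading} is proved by induction on $\dim X$, with the next result in place of the minimal model program.

\begin{theorem}[Equivariant decomposition]\label{thm-decomp}
Let $X$ be a complex projective variety of dimension $m\ge1$ with a surjective endomorphism $f$ and an int-amplified endomorphism $\I$. After replacing $f$ and $\I$ by powers, both lift to an alteration $\widetilde X\to X$ for which one of the following holds. All morphisms below are equivariant for both $f$ and $\I$.
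\begin{enumerate}
\item On $\widetilde X$, either $f$ is polarized or $\delta_f=1$.
\item There is a morphism from $\widetilde X$ to an abelian variety which is generically finite onto its image.
\item There are surjective morphisms $\widetilde X\to Y_i$ with $\dim Y_i<m$, for $i=1,2$, such that $\widetilde X\to Y_1\times Y_2$ is generically finite onto its image.
\item There are a fibration $\widetilde X\to Y$ of relative dimension one and distinct horizontal prime divisors $B_0,B_1$ with $f^{-1}(B_i)=\I^{-1}(B_i)=B_i$.
\end{enumerate}
\end{theorem}

To prove it, we take an equivariant fibration with the smallest possible fibres, and pull back the horizontal ramification of $\I$ by all words in $f$ and $\I$. If finitely many prime divisors appear, then their complement in the smooth locus of a general fibre has virtually nilpotent fundamental group (Theorem \ref{thm-nilpotent}). On a finite cover this produces an Albanese map or a unit. If infinitely many appear, then they define a second equivariant fibration, or else the relative anticanonical divisor is big. The latter forces case (1) (Theorem \ref{thm-big}).

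\begin{remark}
Several ingredients have antecedents in the literature.
\begin{enumerate}
\item[(i)] The division according to whether the ramification is totally invariant comes from \cite{MZ22}. The fibration defined by the pullbacks of the ramification divisor is a version, for two maps, of the dynamical Iitaka fibration of \cite{MZ23}; see also \cite{MWY25}. The use of Chow varieties in Lemma \ref{lem-chow} goes back to Nakayama \cite{Nak10}.
\item[(ii)] For totally invariant ramification, \cite{MZg24} and \cite{MYY24} construct toric fibrations over abelian varieties under klt assumptions. Theorem \ref{thm-cover} has a weaker conclusion, but it is relative and holds for all normal varieties.
\item[(iii)] Theorem \ref{thm-nilpotent} is modelled on the theorem of Franks, Shub and Gromov on expanding maps of compact manifolds; see \cite{Gro81}. Our manifold is not compact and our map is only known to expand on average. We therefore combine the area method of Briend and Duval \cite{BD01} with the averaging argument of Coulhon and Saloff-Coste \cite{CSC93}.
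\item[(iv)] Proposition \ref{prop-abelian} is a quantitative form of Shibata's theorem on abelian varieties. The use of the minimal polynomial there follows \cite{KS16b,Sil17,Shi19}.
\end{enumerate}
\end{remark}

\section{Preliminary}\label{sec-pre}

From here to Section \ref{sec-leading} the ground field is $\CC$. A \textit{fibration} is a surjective morphism with connected fibres between normal projective varieties. A prime divisor is \textit{horizontal} if it dominates the base, and \textit{vertical} otherwise. We write $R_f$ for the ramification divisor of $f$.

\subsection{Endomorphisms and equivariant maps}

\begin{definition}
A \textit{system} is a projective variety $X$ together with a surjective endomorphism $f$ and an int-amplified endomorphism $\I$. These need not commute. A map of systems is \textit{equivariant} if it is so for both endomorphisms. We use the same letters $f,\I$ for the induced endomorphisms of other varieties. The words \textit{after iteration} mean that $f$ and $\I$ may be replaced by positive powers.
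\end{definition}

We shall use the following standard facts freely.
\begin{enumerate}
\item[(a)] A surjective endomorphism is finite. It lifts to the normalization, to the Stein factorization of an equivariant morphism \cite[Lemma 5.2]{CMZ20}, and to the graph of an equivariant rational map.
\item[(b)] Being int-amplified passes to invariant subvarieties, to equivariant surjective images and to equivariant alterations \cite[Section 3]{Men20}.
\item[(c)] If $S$ is closed and $f(S)=S$, then $f$ permutes the components of $S$. If $S$ is closed and $f^{-1}(S)\subseteq S$, then the chain $f^{-n}(S)$ stabilizes, so $f^{-1}(S)=S=f(S)$. We then call $S$ \textit{totally invariant}.
\item[(d)] Let $X$ be normal. Then $f$ is open, and every component of the preimage of a subvariety dominates that subvariety. Hence the components of a totally invariant closed subset are totally invariant after iteration. For an equivariant fibration, $f$ maps each fibre $X_y$ onto $X_{f(y)}$, because $X_y$ is open and closed in $f^{-1}(X_{f(y)})$.
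\item[(e)] Let $X$ be normal, and let $\varphi$ be an equivariant morphism from $X$ which is generically finite onto its image. The union $\Exc(\varphi)$ of the contracted curves is a proper closed subset. It is totally invariant by (a) and (d).
\end{enumerate}

\begin{lemma}\label{lem-chow}
Let $X$ be a system, and let $\CC\subseteq L\subseteq\CC(X)$ be a field stable under $f^*$ and $\I^*$. Then there are an equivariant birational morphism $X'\to X$ and an equivariant fibration $X'\to T$ of systems such that $\CC(T)$ is the algebraic closure of $L$ in $\CC(X)$.
\end{lemma}

\begin{proof}
This algebraic closure is also stable. It defines a rational map from $X$ with irreducible general fibres. Let $T$ be the normalization of the closure of the family of these fibres in the Chow variety of $X$, and let $G_t$ be the cycle given by $t\in T$. Then $f$ induces a dominant rational self-map of $T$.

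There is an integer $j\ge1$ with $f_*G_t=jG_{t'}$ for general $(t,t')$ in the graph of this self-map. By continuity this holds on the whole graph. So $t$ determines $t'$ up to finitely many choices, and the graph is finite and birational over $T$. As $T$ is normal, the self-map is a morphism. The same applies to $\I$. Let $X'$ be the normalized graph of $X\dashrightarrow T$.
\end{proof}

\subsection{Weil divisors}\label{subsec-weil}
Let $X$ be a normal projective variety of dimension $m$. Let $\N_{m-1}(X)$ be the space of Weil $\R$-divisors modulo those having zero intersection with all products of $m-1$ Cartier divisors. It has finite dimension. Let $\PE(X)$ be the closure of the cone of effective classes, and write $E\preceq E'$ if $E'-E\in\PE(X)$.

On $\PE(X)$ the degree $E\cdot H^{m-1}$ is comparable to any norm. Every $E$ satisfies $E\preceq cH$ for some $c$. By the projection formula, a surjective endomorphism $f$ induces an automorphism $f^*$ of $\N_{m-1}(X)$ with inverse $f_*/\deg f$. Hence $f^*\PE(X)=\PE(X)$.

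For a system we always choose $H$ very ample and $\iota>1$ such that $\I^*H-\iota H$ is ample, and we put $e\coloneqq\deg\I$. Then $(\I^n)^*H-\iota^nH$ is nef, so
\begin{equation}\label{eq-contract}
H\cdot((\I^n)^*H)^{m-1}\le\iota^{-n}e^nH^m.
\end{equation}
For $0\preceq E\preceq cH$, the degree of $(\I^*)^{-n}E$ is $e^{-n}E\cdot((\I^n)^*H)^{m-1}\le c\iota^{-n}H^m$. Therefore $(\I^*)^{-n}\to0$ on $\N_{m-1}(X)$.

\subsection{Degree growth}\label{subsec-deg}
Let $f$ be a surjective endomorphism of a projective variety $Z$ of positive dimension. The action of $f^*$ on the real N\'eron-Severi space $\N^1(Z)$ preserves the nef cone. The class $H$ is interior to this cone, and on the cone the degree is comparable to any norm. Hence
$$D_n(Z)\asymp\|(f^*)^n|_{\N^1(Z)}\|\asymp n^\ell\delta^n$$
by the Jordan form. A periodic subvariety $P$ has a type as well: apply this to a power of $f$, and note that $D_{n+1}(P)\asymp D_n(P)$. Clearly $D_n(P)\lesssim D_n(Z)$.

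\begin{lemma}\label{lem-degree}
Let $\varphi_i\colon Z\to W_i$ be finitely many $f$-equivariant surjective morphisms. Then $D_n(W_i)\lesssim D_n(Z)$. If $Z\to\prod W_i$ is generically finite onto its image, then $D_n(Z)\asymp\sum D_n(W_i)$.
\end{lemma}

\begin{proof}
We may discard those $W_i$ which are points. Let $H_i$ be ample on $W_i$. Since $\varphi_i^*$ is injective on $\N^1(W_i)$, we have
$$D_n(W_i)\asymp(f^n)^*\varphi_i^*H_i\cdot H^{\dim Z-1}\lesssim D_n(Z).$$
In the second case $\sum\varphi_i^*H_i$ is big, so a multiple of it is linearly equivalent to $H$ plus an effective divisor.
\end{proof}

\section{Fundamental groups and totally invariant ramification}\label{sec-tir}

In this section $\pi\colon X\to Y$ is an equivariant fibration of systems, of relative dimension $r\ge1$. We assume that there is a reduced divisor $B$, possibly zero, such that
\begin{itemize}
\item all components of $B$ are horizontal, and $f^{-1}(B)=\I^{-1}(B)=B$;
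\item $B$ contains all horizontal components of $R_\I$.
\end{itemize}
Put $U\coloneqq X_{\reg}\setminus B$. Choose a smooth dense open subset $Y^\circ\subseteq Y$ over which $U\to Y$ is smooth and topologically locally trivial, the fibres $X_y$ are normal, and $X_y\cap\Sing X$ has codimension at least two in $X_y$. Put $U^\circ\coloneqq U\cap\pi^{-1}(Y^\circ)$.

\begin{theorem}\label{thm-nilpotent}
For $y\in Y^\circ$, the group $\pi_1(U_y)$ is infinite and virtually nilpotent.
\end{theorem}

The proof uses three known results.
\begin{itemize}
\item \cite[Theorem 1.2]{DNT15}. Let $g$ be a dominant rational self-map of a projective manifold of dimension $m$ whose topological degree exceeds its $(m-1)$-th dynamical degree. Then there is a probability measure $\mu$, with no mass on proper subvarieties, such that the fibres $g^{-n}(o)$ equidistribute to $\mu$ for very general $o$.
\item \cite[Appendix]{BD01}. For a compact subset $J$ of the unit disc $\mathbb D$, there is a constant $C$ such that $\operatorname{diam}(\varphi(J))^2\le C\operatorname{area}(\varphi(\mathbb D))$ for all holomorphic embeddings $\varphi\colon\mathbb D\to\PP^N$.
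\item \cite{Gro81}. A finitely generated group of polynomial growth is virtually nilpotent.
\end{itemize}

\begin{proof}
Embed $X$ by $H$, and use the Fubini-Study distance. By \eqref{eq-contract} and the birational invariance of dynamical degrees \cite{Dan20}, the first result applies to $\I$ on a resolution of $X$. We regard $\mu$ as a measure on $X$. Take a very general point $o\in X$, and put
$$y\coloneqq\pi(o),\qquad \Gamma\coloneqq\pi_1(U_y,o),\qquad P_n\coloneqq\I^{-n}(o).$$
By local triviality it is enough to treat this $y$.

By purity, the branch locus of $\I^n$ in $X_{\reg}$ is a divisor. Its horizontal components lie in $B$, and its vertical components miss $X_y$. So $\I^{-n}(U_y)\to U_y$ is a covering of degree $e^n$, and $\Gamma$ acts on $P_n$ from the right by lifting loops. If $\I^n(y')=y$, then $X_{y'}$ is also a general fibre. Comparing $((\I^n)^*H)^r$ with $H^r$ on it shows that $X_{y'}\to X_y$ has degree at least $\iota^{rn}$. Thus $U_y$ has connected coverings of unbounded degree, and $\Gamma$ is infinite.

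\medskip
\noindent\textbf{Step 1: most lifts of a loop are short.}
Choose a finite set $S$ of loops which generates $\Gamma$ and is closed under reversal. Using line segments in algebraic \'etale coordinates, we may assume that each loop consists of finitely many arcs, each contained in an embedded holomorphic disc in $U_y$ which lies on an algebraic curve.

Consider one such disc, on a curve $G$. The images of the $e^n$ inverse branches of $\I^n$ are disjoint subsets of $\I^{-n}(G)$. Their total area is at most
$$H\cdot\I^{-n}(G)\le\iota^{-n}(\I^n)^*H\cdot\I^{-n}(G)\le\iota^{-n}e^n\,H\cdot G.$$
Let $b(x,s)$ be the diameter of the lift of $s\in S$ starting at $x\in P_n$. The area estimate and the Cauchy-Schwarz inequality give
\begin{equation}\label{eq-short}
\sum_{x\in P_n,\ s\in S}b(x,s)\lesssim\iota^{-n/2}e^n.
\end{equation}

\noindent\textbf{Step 2: almost invariant functions on $\Gamma$.}
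Take $z\in U^\circ\cap\Supp\mu$, and a polydisc $Q\subseteq U^\circ$ around $z$ on which $\pi$ is a coordinate projection. Let $\psi\ge0$ be a $1$-Lipschitz function on $X$, supported in $Q$, with $\psi(z)>0$. By equidistribution,
\begin{equation}\label{eq-mass}
\sum_{x\in P_n}\psi(x)\gtrsim e^n\qquad\text{for }n\gg0.
\end{equation}
Form a graph on $P_n\cap Q$ by joining $x$ to $xs$ whenever the lift of $s$ at $x$ stays in $Q$.

A closed walk in this graph traces a loop in a single slice $Q\cap X_{y'}$ with $\I^n(y')=y$. The intersection of this slice with $\I^{-n}(U_y)$ is a polydisc minus the analytic subset cut out by $\I^{-n}(\Sing X)$. That subset has codimension at least two, so its complement is simply connected. Applying $\I^n$, we see that the word read along the walk is trivial in $\Gamma$.

Let $\mathcal G$ be a connected component of the graph, with a base vertex $x_0$. Reading words from $x_0$ therefore defines a map $\rho\colon\mathcal G\to\Gamma$. It satisfies $x=x_0\rho(x)$, so it is injective. Define $u\colon\Gamma\to\R_{\ge0}$ by $u(\rho(x))=\psi(x)$, and by $u=0$ outside $\rho(\mathcal G)$. We claim that
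$$|u(\rho(x)s)-u(\rho(x))|\le b(x,s)\qquad(x\in\mathcal G,\ s\in S).$$
If the lift stays in $Q$, then $\rho(x)s=\rho(xs)$ and this is the Lipschitz bound. Otherwise $\psi$ vanishes somewhere on the lift, so both $\psi(x)$ and $\psi(xs)$ are at most $b(x,s)$. As $u(\rho(x)s)$ is either $0$ or $\psi(xs)$, the claim follows.

Since $S$ is closed under reversal, the claim gives
$$\|\nabla u\|_1\coloneqq\sum_{\gamma\in\Gamma,\ s\in S}|u(\gamma s)-u(\gamma)|\le2\sum_{x\in\mathcal G,\ s\in S}b(x,s).$$
Sum over the components $\mathcal G$, and compare \eqref{eq-short} with \eqref{eq-mass}. For each large $n$, some component gives a function $u\ne0$ with
$$\#\Supp u\le e^n,\qquad\|\nabla u\|_1\le C\iota^{-n/2}\|u\|_1,$$
where $C$ does not depend on $n$.

\medskip
\noindent\textbf{Step 3: polynomial growth.}
If $\gamma\in\Gamma$ has word length at most $\iota^{n/2}/(2C)$, then $\|u(\,\cdot\,\gamma)-u\|_1\le\|u\|_1/2$. Hence
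$$\sum_{a\in\Supp u}u(a\gamma)\ge\|u\|_1/2.$$
The sum of the left side over all $\gamma\in\Gamma$ is at most $e^n\|u\|_1$. So the ball of radius $\iota^{n/2}/(2C)$ has at most $2e^n$ elements. Thus $\Gamma$ has polynomial growth, and Gromov's theorem applies.
\end{proof}

We now pass from the fibres to a finite cover of $X$ to which both endomorphisms lift.

\begin{theorem}\label{thm-cover}
There is an equivariant finite alteration $\widehat X\to X$ with the following property. Let $\widehat X\to\widehat Y$ be the Stein factorization of $\widehat X\to Y$, and let $\widehat B$ be the preimage of $B$. Then one of the following holds.
\begin{enumerate}
\item The Albanese map of a resolution of $\widehat X$ is not constant on the general fibre over $\widehat Y$.
\item Some non-zero divisor supported on $\widehat B$ is linearly equivalent to a vertical divisor.
\end{enumerate}
\end{theorem}

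\begin{proof}
\textbf{Step 1: an invariant local system.}
For $x\in U^\circ$ put $\Gamma_x\coloneqq\pi_1(U_{\pi(x)},x)$. By Theorem \ref{thm-nilpotent} it has a normal nilpotent subgroup of some finite index $k$. Let $\Gamma_x^k$ be the subgroup generated by all $k$-th powers. It is nilpotent. The quotient $\Gamma_x/\Gamma_x^k$ is finitely generated, virtually nilpotent and of finite exponent, hence finite. So $\Gamma^k_x$ is an infinite finitely generated nilpotent group, and the corresponding pointed cover $V_x\to U_{\pi(x)}$ has $H^1(V_x,\Q)\ne0$.

The covers $V_x$ form an algebraic family. Indeed, the projection $U^\circ\times_YU^\circ\to U^\circ$ is locally trivial and has the diagonal section. The fundamental group of its total space is therefore $\Gamma_x\rtimes\pi_1(U^\circ)$, and we take the finite \'etale cover given by $\Gamma_x^k\rtimes\pi_1(U^\circ)$. Let $\mathbb H$ be the local system on $U^\circ$ with fibres $H^1(V_x,\Q)$. Its monodromy along a loop $\gamma\in\Gamma_x$ is the action of $\gamma$ by deck transformations.

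Over a dense open subset the family has a smooth compactification $\overline V_x$ with relative normal crossing boundary. The weight one parts $W_1H^1(V_x,\Q)=H^1(\overline V_x,\Q)$ are stable under monodromy, so they define a local subsystem $W_1\mathbb H$ on $U^\circ$. Put $\mathbb L\coloneqq W_1\mathbb H$ if this is non-zero, and $\mathbb L\coloneqq\mathbb H$ otherwise.

For general $x$, the map $f$ is a dominant morphism to $U_{\pi f(x)}$ from the complement in $U_{\pi(x)}$ of a closed subset of codimension at least two. It thus induces a homomorphism $\Gamma_x\to\Gamma_{f(x)}$, which sends $k$-th powers to $k$-th powers. So it lifts to the pointed covers and gives a morphism of mixed Hodge structures
$$H^1(V_{f(x)},\Q)\to H^1(V_x,\Q).$$
This morphism is injective by dominance, hence bijective. It is locally constant in $x$ over a dense open subset, by generic topological triviality. Therefore $f^*\mathbb L\cong\mathbb L$ over a dense open subset. The same holds for $\I$.

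\medskip
\noindent\textbf{Step 2: $\mathbb L$ has finite monodromy.}
If $W_1\mathbb H=0$, the residues embed $\mathbb H$ in the permutation local system on the boundary components of $\overline V_x$, and we are done.

Otherwise, over a dense open subset, $\mathbb L$ is the first cohomology of the abelian scheme $\mathcal A$ formed by the Albanese varieties of the $\overline V_x$. By Step 1 and \cite[4.4.3]{Del71}, $\I^*\mathcal A$ and $\mathcal A$ are generically isogenous. By Zarhin's trick, $(\mathcal A\times\mathcal A^\vee)^4$ has a principal polarization. It defines a rational map $\kappa$ from $X$ to the minimal compactification of the moduli space, on which the Hodge class $\lambda$ is ample \cite[Chapter V, Section 2]{FC90}.

Let $\nu\colon G\to X$ be a non-constant morphism from a smooth projective curve whose image contains a very general point. Put $\eta(\nu)\coloneqq\deg(\kappa\circ\nu)^*\lambda$. Since $\kappa$ is given by sections of a fixed multiple of $H$, we have $\eta(\nu)\le c\deg\nu^*H$ with $c$ independent of $\nu$. Moreover, $\eta(\nu)$ is the normalized degree of the Hodge bundle of a semistable model (loc.\ cit.). This degree is invariant under isogeny in characteristic zero, so $\eta(\I\circ\nu)=\eta(\nu)$.

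Choose a finite cover $p\colon G_n\to G$ and $\nu_n\colon G_n\to X$ with $\I^n\circ\nu_n=\nu\circ p$. Then
$$\deg p\cdot\eta(\nu)=\eta(\nu_n)\le c\deg\nu_n^*H\le c\,\iota^{-n}\deg p\cdot\deg\nu^*H.$$
Letting $n\to\infty$ gives $\eta(\nu)=0$. So $\kappa$ is constant. A polarized abelian variety has finitely many automorphisms, so the monodromy is finite.

\medskip
\noindent\textbf{Step 3: the cover.}
Let $\widehat U\to U^\circ$ be the Galois cover defined by the kernel of the monodromy of $\mathbb L$, and let $\sigma\colon\widehat X\to X$ be the normalization of $X$ in $\widehat U$. By Step 1, $f\circ\sigma$ trivializes $\mathbb L$ over a dense open subset, so it factors through $\sigma$ there. Thus $f$ lifts to a dominant rational self-map of $\widehat X$. This lift is a morphism, because $\widehat X$ is normal and $\sigma$ is finite. The same holds for $\I$.

Let $\hat x\in\widehat U$ be a general point, with images $x\in X$ and $\hat y\in\widehat Y$. The fibre $\widehat U_{\hat y}$ is the pointed cover of $U_{\pi(x)}$ given by the kernel $\widehat\Gamma_x\supseteq\Gamma_x^k$ of the action of $\Gamma_x$ on $\mathbb L_x$. Hence
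$$H^1(\widehat U_{\hat y},\Q)=H^1(V_x,\Q)^{\widehat\Gamma_x}\supseteq\mathbb L_x.$$
These inclusions are locally constant in $\hat x$, the system $\sigma^*\mathbb L$ is constant, and the fibres $\widehat U_{\hat y}$ are connected. So the classes in $\mathbb L_x\subseteq H^1(\widehat U_{\hat y},\Q)$ are fixed by the monodromy over a dense open subset of $\widehat Y$.

Suppose that $W_1\mathbb H\ne0$. These classes then have weight one, so they come from the fibre over $\hat y$ of a resolution of $\widehat X$. By the global invariant cycle theorem \cite[Theorem 4.1.1]{Del71}, they extend to that resolution. This gives (1).

Suppose that $W_1\mathbb H=0$. Then a smooth compactification of $\widehat U_{\hat y}$ has irregularity zero, so $H^1(\widehat U_{\hat y},\Z)=\OO(\widehat U_{\hat y})^*/\CC^*$. This group is non-zero and has trivial monodromy. A non-constant unit has a non-zero divisor on the normal projective variety $\widehat X_{\hat y}$, supported on $\widehat B$. The multiplicities are the values of its cohomology class on meridians, so the divisor is invariant under monodromy. It is therefore the restriction of a divisor $E$ supported on $\widehat B$. The divisor $E$ is principal on every general fibre, hence linearly equivalent to a vertical divisor. This gives (2).
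\end{proof}

\section{Positivity of the relative anticanonical divisor}\label{sec-pos}

In this section $\pi\colon X\to Y$ is any equivariant fibration of systems, with $\dim X=m$ and relative dimension $r\ge1$. Let $\F\subseteq T_X$ be the saturated subsheaf tangent to the general fibres, and put $K_\F\coloneqq-c_1(\F)$. Let $X^\circ$ be the open set where $X$ is smooth and $\F$ is a subbundle. Its complement has codimension at least two.

\begin{definition}\label{def-primitive}
We denote by $\Sigma$ the set of prime components of the divisors $w^*P$, where $P$ is a horizontal component of $R_\I$ and $w$ is a word in $f$ and $\I$, possibly empty. All members of $\Sigma$ are horizontal.

We call $\pi$ \textit{primitive} if every field $\CC(Y)\subseteq L\subseteq\CC(X)$ which is stable under $f^*$ and $\I^*$ after iteration has transcendence degree $0$ or $r$ over $\CC(Y)$.
\end{definition}

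\begin{theorem}\label{thm-big}
Suppose that $\pi$ is primitive, and that $H\preceq E$ for an effective divisor $E$ supported on members of $\Sigma$. Then, after iteration, $f$ is polarized or $\delta_f=1$.
\end{theorem}

We need three lemmas. The first bounds $-K_\F$ from below, and the second bounds it from above.

\begin{lemma}\label{lem-face}
Every $P\in\Sigma$ satisfies $P\preceq-cK_\F$ for some $c>0$.
\end{lemma}

\begin{proof}
On $X^\circ\cap f^{-1}(X^\circ)$, the determinant of $df\colon\F\to f^*\F$ gives
$$f^*(-K_\F)\sim-K_\F+R_{f,\F}$$
with $R_{f,\F}$ effective. The horizontal parts of $R_{f,\F}$ and $R_f$ agree, since $\pi$ is smooth at the generic point of a horizontal divisor and $f$ is generically \'etale on $Y$. The same holds for $\I$. As $(\I^*)^{-n}\to0$, we get
$$-K_\F=\sum_{j\ge1}(\I^*)^{-j}R_{\I,\F}\in\PE(X).$$

Let $\mathcal C$ be the cone of classes $E$ with $0\preceq E\preceq-cK_\F$ for some $c>0$. It is the intersection of its linear span with $\PE(X)$. Since $-K_\F\preceq f^*(-K_\F)$, we have $\mathcal C\subseteq f^*\mathcal C$. The two spans have the same dimension, so $f^*\mathcal C=\mathcal C$. Likewise $\I^*\mathcal C=\mathcal C$. Hence $\mathcal C$ contains $R_{\I,\F}$, all the divisors $w^*R_{\I,\F}$, and their components.
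\end{proof}

\begin{lemma}\label{lem-wronskian}
Let $L$ be an ample $\Q$-divisor on $X$ such that $L-H$ is big on the generic fibre of $\pi$. Then $-K_\F\preceq(r+1)L$.
\end{lemma}

\begin{proof}
Take a general point $x$ of a general fibre $X_y$. For $j$ large and divisible, $j(L-H)$ has a section on $X_y$ which does not vanish at $x$. As $H$ is very ample, the sections of $jL$ on $X_y$ generate $j$-jets at $x$. By Serre vanishing they extend to $X$.

On $X^\circ$, the $j$-jets of sections of $jL$ along the leaves of $\F$ form a vector bundle of rank $N=\binom{j+r}{r}$. It is filtered with graded pieces $\operatorname{Sym}^i\F^\vee\otimes\OO(jL)$ for $0\le i\le j$. So its determinant is
$$Nj\Big(L+\frac{1}{r+1}K_\F\Big).$$
Choose $N$ global sections of $jL$ whose jets form a basis at $x$. The wedge product of their jets is a non-zero section of this determinant on $X^\circ$, and it extends to $X$ by normality.
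\end{proof}

Let $V$ be the geometric generic fibre of $\pi$. It is a normal projective variety over $\Omega\coloneqq\overline{\CC(Y)}$, a field abstractly isomorphic to $\CC$. Extending $f^*|_{\CC(Y)}$ to an automorphism of $\Omega$, we obtain a finite surjective semilinear self-map of $V$, and similarly for $\I$. Let $\N_V$ be the image of $\N^1(X)\to\N^1(V)$, and let $\mathcal N\subseteq\N_V$ be the cone of nef classes. Then $f^*$ and $\I^*$ act invertibly on $\N_V$. They and their inverses preserve nefness, ampleness and bigness.

\begin{lemma}\label{lem-nefbig}
Suppose that $\pi$ is primitive and $\varepsilon H\preceq-K_\F$ for some $\varepsilon>0$. Then every non-zero class in $\mathcal N$ is big.
\end{lemma}

\begin{proof}
We may assume $r\ge2$. The hypothesis gives $-K_V\cdot A^{r-1}\ge\varepsilon H\cdot A^{r-1}$ for all $A\in\mathcal N$. Let $D\in\mathcal N$ be a class which is not big, so that $D^r=0$. For $t>0$, the ample class $A=H+tD$ satisfies
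$$A^r=A^r-(tD)^r\le r\,H\cdot A^{r-1}.$$
Choose a rational class $A'\in\N_V$ near $A$ with $A'-A$ ample and $A'^r\le(r+1)H\cdot A'^{r-1}$.

Recall the theorem of Miyaoka and Mori (\cite{MM86}, \cite[Theorem II.5.8]{Kol96}). If a curve $G_0\subseteq V_{\reg}$ has $K_V\cdot G_0<0$ and $M$ is nef, then through each point of $G_0$ there is a rational curve $G$ with $M\cdot G\le2r(M\cdot G_0)/(-K_V\cdot G_0)$. Apply it with $M=A'$, and with $G_0$ a general complete intersection of multiples of $A'$ through a given smooth point $x$. We get a curve $G\ni x$ with
$$(H+tD)\cdot G\le c\coloneqq2r(r+1)/\varepsilon.$$
Curves of degree at most $c$ have finitely many numerical classes. Letting $t\to\infty$, we find $G\ni x$ with $H\cdot G\le c$ and $D\cdot G=0$.

Take $x$ very general, so that every big class is positive on every curve through $x$. Then the set of non-big classes in $\mathcal N$ is the union of the finitely many faces $\mathcal N\cap G^\perp$ with $x\in G$ and $H\cdot G\le c$. The maximal ones among these faces are the maximal convex subsets of the union, so $f^*$ and $\I^*$ permute them.

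Suppose that the lemma fails. After iteration, a non-zero such face $\Phi$ is preserved by $f^*$ and $\I^*$. Take $D$ in its relative interior. A curve is $D$-trivial if and only if all of $\Phi$ vanishes on it. So the collection of $D$-trivial curves is preserved by $f$, by $\I$, and by $\operatorname{Gal}(\Omega/\CC(Y))$.

Let $V\dashrightarrow V'$ be the nef reduction of $D$ (\cite{BCE+02}; see \cite[Theorem 2.1]{Amb04} for real classes). This is an almost holomorphic map with connected fibres such that $D\equiv0$ on the general fibre, and a curve through a very general point is contracted if and only if it is $D$-trivial. We have $\dim V'>0$ because $D\ne0$, and $\dim V'<r$ because of the curves found above.

The field $\Omega(V')$ consists of the functions which are constant on all $D$-trivial curves through a very general point. It is therefore stable under $f^*$, $\I^*$ and the Galois group. Since Galois orbits are finite, it is algebraic over its fixed field $L=\Omega(V')\cap\CC(X)$. So $L$ is stable and has transcendence degree $\dim V'$ over $\CC(Y)$. This contradicts primitivity.
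\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-big}]
By Lemma \ref{lem-face}, $\varepsilon H\preceq-K_\F$ for some $\varepsilon>0$. By the Perron-Frobenius theorem for cones \cite{Bir67}, there is a non-zero $D\in\mathcal N$ with $f^*D=qD$ and $q>0$. It is big by Lemma \ref{lem-nefbig}. Rescale $D$ so that $D-H$ is big on $V$, and choose $b$ such that $bH-D$ is ample on $V$.

For $n\in\Z$, choose a rational number $t_n\in[bq^n,2bq^n]$ and put $L_n\coloneqq t_n(f^*)^{-n}H$. This is an ample rational class on $X$. On $V$, the class
$$L_n-H=(f^*)^{-n}(t_nH-q^nD)+(D-H)$$
is big. Lemma \ref{lem-wronskian} gives $\varepsilon H\preceq(r+1)L_n$. Applying $(f^*)^n$, we get
$$\varepsilon\,(f^*)^nH\preceq2b(r+1)q^nH\qquad(n\in\Z).$$
So $f^*/q$ generates a relatively compact group of automorphisms of $\N^1(X)$. Averaging $H$ over its closure gives an ample real class with eigenvalue $q$ (cf.\ \cite[Proposition 2.9]{MZ18}). In particular $q^m=\deg f$.

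After iteration, $q$ is a positive integer. The eigenspace is then rational and contains an ample Cartier class. If $q=1$, then $\delta_f=1$. If $q>1$, numerical equivalence can be replaced by linear equivalence \cite[Lemma 2.3]{NZ10}, so $f$ is polarized.
\end{proof}

\section{Proof of Theorem \ref{thm-decomp}}

\begin{proof}[Proof of Theorem \ref{thm-decomp}]
Allowing iteration, consider all equivariant alterations of $X$ together with an equivariant fibration onto a system $Y$ with $\dim Y<m$. The constant map from the normalization is one. Choose one with $\dim Y$ maximal, and rename it $\pi\colon X\to Y$. By Lemma \ref{lem-chow}, $\pi$ is primitive. The same is true after a further equivariant alteration and Stein factorization. We shall use the following observation twice.

\begin{itemize}
\item[$(*)$] If an equivariant dominant rational map $X\dashrightarrow T$ of systems is not constant on the general fibre of $\pi$, and $\dim T<m$, then case (3) holds.
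\end{itemize}
Indeed, $\CC(X)$ is algebraic over the compositum of $\CC(Y)$ and $\CC(T)$ by primitivity, and we take for $\widetilde X$ the normalized graph. Let $\Sigma$ be as in Definition \ref{def-primitive}.

\medskip
\noindent\textbf{Case 1: $\Sigma$ is infinite.}
Choose a finitely generated field $k_0$ over which $X$, a resolution of $X$, the maps $f,\I$ and the components of $R_\I$ are defined. The divisor class group of the model of $X$ over $k_0$ is a quotient of the Picard group of its resolution. It is finitely generated, by the N\'eron-Severi and Mordell-Weil-N\'eron theorems \cite[Chapter 6]{Lan83}. The divisors $w^*P$ of Definition \ref{def-primitive} are defined over $k_0$, and together they have infinitely many components over $k_0$. So some non-zero principal divisor is supported on members of $\Sigma$.

Let $L$ be the field generated by all rational functions whose divisors are supported on members of $\Sigma$. It is stable under $f^*$ and $\I^*$, and it contains a function which is not constant on the general fibre of $\pi$. Let $T$ be given by Lemma \ref{lem-chow}. If $\dim T<m$, we apply $(*)$.

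If $\dim T=m$, then $m$ of these functions are algebraically independent. Let $E$ be the sum of their polar divisors. On a suitable resolution, the moving part of $|E|$ is nef and big, so a multiple of it is linearly equivalent to the pullback of $H$ plus an effective divisor. Pushing forward gives $H\preceq jE$ for some $j$. By Theorem \ref{thm-big} we are in case (1).

\medskip
\noindent\textbf{Case 2: $\Sigma$ is finite.}
The union $B$ of its members satisfies the assumptions of Section \ref{sec-tir}. Replace $X,Y,B$ by $\widehat X,\widehat Y,\widehat B$ from Theorem \ref{thm-cover}.

Suppose that Theorem \ref{thm-cover}(1) holds. Let $A$ be the Albanese variety of a resolution of $X$, and let $T$ be the closure of the image of $X\dashrightarrow A$. By the universal property, $f$ and $\I$ induce surjective endomorphisms of $A$ and $T$. If $\dim T=m$, the normalized graph gives case (2). Otherwise we apply $(*)$.

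Suppose that Theorem \ref{thm-cover}(2) holds. After iteration each component of $B$ is totally invariant. Then $f^*$ and $\I^*$ act diagonally, with positive integer entries, on the space of $\Q$-divisors supported on $B$. Those which are $\Q$-linearly equivalent to vertical divisors form a non-zero stable subspace, and it contains a common eigenvector $E$. We may assume that $E$ is the horizontal part of the divisor of a rational function $u$.

If $f^*E=qE$, then $f^*u/u^q$ has no horizontal zero or pole, so it lies in $\CC(Y)$. The same applies to $\I$. Hence the field $\CC(Y)(u)$ is stable. By primitivity, $\pi$ has relative dimension one. A horizontal zero $B_0$ and a horizontal pole $B_1$ of $u$ give case (4).
\end{proof}

\section{Leading factors, Proof of Theorem \ref{thm-leading}}\label{sec-leading}

Let $Z$ be a projective variety on which some power of $f$ acts as a surjective endomorphism. We call $Z$ \textit{good} if its first dynamical degree is $1$, or if it satisfies the conclusion of Theorem \ref{thm-leading}. The three lemmas below do not involve $\I$.

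\begin{lemma}\label{lem-good}
Let $Z\to W$ be an $f$-equivariant surjective morphism with $D_n(Z)\asymp D_n(W)$. If $W$ is good, so is $Z$. The converse holds if the morphism is generically finite.
\end{lemma}

\begin{proof}
The converse is clear. For the first assertion, let $W\leftarrow W'\to W''$ be as in Theorem \ref{thm-leading}. The components of $Z\times_WW'$ dominating $Z$ are generically finite over $Z$ and surject onto $W'$. They form a non-empty finite set, which $f\times f$ maps to itself. So one of them is periodic, and we take its normalization as $Z'$.
\end{proof}

\begin{lemma}\label{lem-good-abelian}
Let $f$ be a surjective endomorphism of an abelian variety $A$. Then every $f$-periodic subvariety $Z\subseteq A$ is good.
\end{lemma}

\begin{proof}
We may assume that $f(Z)=Z$, and that $Z$ lies in no translate of a proper abelian subvariety. Write $f=\varphi+a$ with $\varphi$ an isogeny. Let $S$ be the identity component of the stabilizer of $Z$. Then $\varphi(S)=S$. By Ueno's theorem \cite[Theorem 10.9]{Uen75}, $Z/S$ is a point or of general type, so its surjective endomorphisms have finite order \cite{KO75}. After iteration, $f$ is the identity on $Z/S$, and hence on $A/S$. Thus $(\varphi-1)A\subseteq S$.

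For $j\gg0$, put $W\coloneqq A/(\ker(\varphi-1)^j)^0$ and $W_1\coloneqq A/(\varphi-1)^jA$. Then $A\to W\times W_1$ is an isogeny. Since $\varphi-1$ is an isogeny of $W$, the subgroup $S$ surjects onto $W$, and so does $Z$. Since $\varphi$ is unipotent on $W_1$, the sequence $D_n(W_1)$ grows at most polynomially. By Lemma \ref{lem-degree},
$$D_n(W)\lesssim D_n(Z)\lesssim D_n(A)\asymp D_n(W)+D_n(W_1).$$
If $D_n(Z)$ grows exponentially, it follows that $D_n(W)\asymp D_n(Z)$.
\end{proof}

\begin{lemma}\label{lem-good-curve}
Let $\pi\colon Z\to W$ be an $f$-equivariant fibration of relative dimension one. Suppose that there are distinct horizontal prime divisors $P_0,P_1$ with $f^{-1}(P_i)=P_i$. If $W$ is good, so is $Z$.
\end{lemma}

\begin{proof}
Let $q$ be the degree of $f$ between general fibres. Then $f^*P_i=qP_i$. Let $H_W$ be ample on $W$. For large $c$ and $c'$ we have $P_0\preceq cH$ and $H\preceq cP_0+c'\pi^*H_W$. Hence
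$$D_n(Z)\asymp q^n+D_n(W).$$
By Lemma \ref{lem-good}, we may assume that $q$ exceeds the first dynamical degree of $W$. Then $q\ge2$, $D_n(Z)\asymp q^n$ and $D_n(W)=o(q^n)$.

The maps between general fibres are ramified, so these fibres are rational by the Hurwitz formula. Choose integers $a_0,a_1>0$ such that $E\coloneqq a_0P_0-a_1P_1$ has degree zero on them. Then $E\sim M$ for a vertical divisor $M$, and $(f^n)^*M\sim q^nM$. We claim that $E$ is torsion in $\Cl(Z)$.

Let $\rho\colon\widetilde Z\to Z$ be a resolution. Taking strict transforms defines a homomorphism $\theta$ from $\Cl(Z)$ to the quotient of $\N^1(\widetilde Z)$ by the span of the exceptional divisors. An effective vertical divisor $M'$ satisfies $M'\le\pi^*G$ for an effective Cartier divisor $G$ on $W$. The strict transform of $(f^n)^*M'$ then lies between $0$ and $\rho^*\pi^*(f^n)^*G$, so its class has norm $O(D_n(W))$. Applying this to the positive and negative parts of $M$ gives $q^n\theta(M)=o(q^n)$. Thus $\theta(E)=\theta(M)=0$.

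Let $\alpha\colon\widetilde Z\to A$ be the Albanese map, and let $\varphi$ be the linear part of the endomorphism of $A$ induced by $f$. Consider
$$\beta\coloneqq\rho_*\alpha^*\colon\Pic^0(A)\to\Cl(Z).$$
Since $\theta(E)=0$, a positive multiple of $E$ equals $\beta(\xi)$ for some $\xi$. The map $\beta$ is injective, because a numerically trivial exceptional divisor is zero. It is the pullback by the morphism $Z_{\reg}\to A$, so $f^*\beta=\beta\varphi^*$. Hence $\varphi^*\xi=q\xi$.

Suppose that $\xi$ is not torsion. Then $\varphi-q$ is not an isogeny, so $\varphi^*\omega=q\omega$ for a non-zero holomorphic $1$-form $\omega$ on $A$. This form does not vanish on $T\coloneqq\alpha(\widetilde Z)$. Choose a translation invariant K\"ahler form $\Theta\ge i\omega\wedge\bar\omega$ representing an ample class. Then
$$q^{2n}\int_Ti\omega\wedge\bar\omega\wedge\Theta^{\dim T-1}\le\int_T(\varphi^n)^*\Theta\wedge\Theta^{\dim T-1}\asymp D_n(T).$$
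By Lemma \ref{lem-degree}, applied to the graph of $Z\dashrightarrow T$, we have $D_n(T)\lesssim D_n(Z)\asymp q^n$. This contradiction proves the claim.

So a positive multiple of $E$ is the divisor of a rational function $u$, and $f^*u=cu^q$ for a constant $c$. Thus $u\colon Z\dashrightarrow\PP^1$ is equivariant for the polarized map $t\mapsto ct^q$. We take its normalized graph as $Z'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-leading}]
We first work over $\CC$. We show by induction on $\dim X$ that every $f$-periodic subvariety $Z$ of a system $X$ is good. This is clear if $X$ is a point. The induction hypothesis has the following consequence.
\begin{itemize}
\item[$(**)$] If $Z$ lies in a closed subset $S\subsetneq X$ with $f(S)=\I(S)=S$, then $Z$ is good.
\end{itemize}
Indeed, after iteration the components of $S$ are systems of smaller dimension.

Let $\sigma\colon\widetilde X\to X$ be as in Theorem \ref{thm-decomp}, and assume $f(Z)=Z$. By $(**)$ we may assume $Z\not\subseteq\sigma(\Exc(\sigma))$. The components of $\sigma^{-1}(Z)$ dominating $Z$ are then generically finite over $Z$, and one of them is periodic. By Lemma \ref{lem-good} we may therefore assume $X=\widetilde X$. We treat the four cases of Theorem \ref{thm-decomp}.

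Case (1) is immediate. In cases (2) and (3), by $(**)$ we may assume that $Z$ is not contained in the exceptional locus of the given morphism. So $Z$ is generically finite over its image. In case (2) we conclude by Lemmas \ref{lem-good-abelian} and \ref{lem-good}. In case (3), the images $W_i\subseteq Y_i$ of $Z$ are good by induction. One of them satisfies $D_n(W_i)\asymp D_n(Z)$ by Lemma \ref{lem-degree}, and Lemma \ref{lem-good} applies.

In case (4), let $\pi\colon X\to Y$ be the fibration. Call $y\in Y$ \textit{ordinary} if $X_y$ is an irreducible curve disjoint from $B_0\cap B_1$. General points are ordinary. Since $f$ and $\I$ map fibres onto fibres, they map ordinary points to ordinary points. They are open on $Y$, so the closure $S\subsetneq Y$ of the set of other points is totally invariant. By $(**)$, applied to $\pi^{-1}(S)$, we may assume that $W\coloneqq\pi(Z)$ is not contained in $S$.

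By induction $W$ is good. If $Z\to W$ is generically finite, we are done. Otherwise $Z$ contains the curve $X_y$ for general $y\in W$, and $B_0$ and $B_1$ cut out disjoint non-empty finite sets on this curve. So the preimages of $B_0$ and $B_1$ in the normalization $Z^\nu$ of $Z$ have distinct divisorial components $P_0,P_1$ dominating $W$. These are totally invariant after iteration. We apply Lemma \ref{lem-good-curve} to the Stein factorization of $Z^\nu\to W$, and conclude by Lemma \ref{lem-good}.

Finally, suppose that the data are defined over $\Qb$. The diagram obtained over $\CC$ descends to a finitely generated $\Qb$-algebra, and we specialize it at a general closed point. This preserves normality, surjectivity, generic finiteness and condition (2). By flatness it also preserves all the intersection numbers $D_n(W)$.
\end{proof}

\section{Height estimates}\label{sec-height}

We return to $\Qb$. On each projective variety, $h\ge1$ denotes an ample height; any two such heights are comparable. We have $h\circ\varphi\lesssim h$ for every morphism $\varphi$, and $h\circ\varphi\asymp h$ if $\varphi$ is finite. Enlarging $K$ only enlarges the sets $Z(d)$, so we may assume that any given finite set of varieties and morphisms is defined over $K$. Implied constants may depend on these data and on $d$, but never on $x$ or $n$. We refer to \cite[Part B]{HS00} for the theory of heights.

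The following lemma refines the upper bound in \cite{Mat20} by identifying the power of $n$.

\begin{lemma}\label{lem-upper}
Let $f$ be a surjective endomorphism of a projective variety, and let $Z$ be an $f$-invariant closed subset of type at most $(\delta,\ell)$, where $\delta>1$. Then $h(f^n(x))\lesssim n^\ell\delta^nh(x)$ for all $x\in Z(\Qb)$ and $n\ge1$.
\end{lemma}

\begin{proof}
We may pass to the stable image of $Z$, to a power of $f$, to a component, and to its normalization. So assume that $Z$ is a normal variety with $f(Z)=Z$. A multiple of a numerically trivial Cartier divisor on $Z$ is pulled back from $\Pic^0$ of an abelian variety, so its height is $O(\sqrt h)$.

Let $\mathbf h$ be the vector of heights of a rational basis of $\N^1(Z)$ containing $H$. Then $\mathbf h\circ f=M\mathbf h+O(\sqrt h)$, where $M$ represents $f^*$. We have $\|M^n\|\lesssim a_n\coloneqq(n+1)^\ell\delta^n$. Therefore
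$$h(f^n(x))\lesssim a_nh(x)+\sum_{j<n}a_{n-1-j}\sqrt{h(f^j(x))}.$$
Put $b_n\coloneqq\max_{j\le n}h(f^j(x))/a_j$. Since $a_{n-1-j}\le\delta^{-j}a_n$ and $\sum_j\delta^{-j}\sqrt{a_j}<\infty$, we obtain $b_n\lesssim h(x)+\sqrt{b_n}$. Hence $b_n\lesssim h(x)$.
\end{proof}

\begin{proposition}\label{prop-abelian}
Let $A$ be an abelian variety of dimension $m$, with a surjective endomorphism $f$ of type $(\delta,\ell)$, where $\delta>1$. For each $d$ there is a closed subset $S\subsetneq A$ such that
$$h(f^n(x))\gtrsim n^\ell\delta^n\,h(x)^{1-m}\qquad(n\ge1,\ x\in A(d)\setminus S).$$
\end{proposition}

\begin{proof}
Write $f=\varphi+a$ with $\varphi$ an isogeny, and let $P\in\Z[t]$ be the minimal polynomial of $\varphi$. Among the roots of $P$ of largest modulus, choose one, $\lambda$, of largest multiplicity $\nu$. In $\operatorname{End}(A)\otimes\R$ we have $\|\varphi^n\|\lesssim n^{\nu-1}|\lambda|^n$. As $D_n(A)$ is the value of a quadratic form at $\varphi^n$, we get
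\begin{equation}\label{eq-abdeg}
n^\ell\delta^n\lesssim n^{2\nu-2}|\lambda|^{2n}.
\end{equation}
In particular $|\lambda|>1$.

Let $p$ be the minimal polynomial of $\lambda$, of degree $k$, and write $P=p^\nu Q$. Then $k\nu\le2m$. If $\lambda$ is real, then even $k\nu\le m$. Indeed, $H_1(A,\CC)$ is the sum of the tangent representation and its conjugate. So a real $\lambda$ has multiplicity at least $2\nu$ in the characteristic polynomial, which is rational of degree $2m$.

Define a morphism $\psi\colon A\to A$ by $\psi(x)\coloneqq Q(\varphi)(f(x)-x)$. Then $\psi\circ f=\varphi\circ\psi$. The morphism $p(\varphi)^{\nu-1}\circ\psi$ is not constant, because $P$ does not divide $(t-1)p^{\nu-1}Q$. Let $S$ be the preimage under this morphism of the finite set of torsion points in $A(d)$.

Let $x\in A(d)\setminus S$ and $y\coloneqq\psi(x)$. Equip $A(\Qb)\otimes\R$ with the Euclidean norm $|\cdot|$ whose square is a N\'eron-Tate height, and extend it to a Hermitian norm on the complexification. The operator $\varphi$ is bounded for this norm. The annihilator of $y$ in $\Q[t]$ is $(p^\nu)$, so $y,\varphi y,\dots,\varphi^{k\nu-1}y$ form a basis of a lattice. Every non-zero vector of this lattice comes from a non-torsion point of $A(d)$, so it has length $\gtrsim1$ by Northcott's theorem. In particular $|y|\gtrsim1$. By Minkowski's theorem,
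\begin{equation}\label{eq-covol}
|y\wedge\varphi y\wedge\dots\wedge\varphi^{k\nu-1}y|\gtrsim1.
\end{equation}

For each root $\mu$ of $p$, let $y_\mu$ be the component of $y$ in the generalized $\mu$-eigenspace, and put
$$w_\mu\coloneqq y_\mu\wedge(\varphi-\mu)y_\mu\wedge\dots\wedge(\varphi-\mu)^{\nu-1}y_\mu.$$
The vectors $(\varphi-\mu)^jy_\mu$ are obtained from the above basis by an invertible matrix independent of $y$. So they have norm $\lesssim|y|$, and
$$|w_\mu|\lesssim|y|^\nu,\qquad\prod_\mu|w_\mu|\gtrsim1,$$
the latter by \eqref{eq-covol}. If $\lambda$ is real, we get $|w_\lambda|\gtrsim|y|^{\nu-k\nu}$. If not, then $|w_\lambda|=|w_{\bar\lambda}|$, and we get $|w_\lambda|\gtrsim|y|^{\nu-k\nu/2}$. In both cases $|w_\lambda|\gtrsim|y|^{\nu-m}$.

For $n\ge\nu$, the binomial formula gives
$$\Big(\bigwedge_{j=0}^{\nu-2}(\varphi-\lambda)^jy_\lambda\Big)\wedge\varphi^ny_\lambda=\binom{n}{\nu-1}\lambda^{n-\nu+1}\,w_\lambda.$$
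The projection onto the $\lambda$-component is a fixed polynomial in $\varphi$. Hence
$$|\varphi^ny|\gtrsim|\varphi^ny_\lambda|\gtrsim n^{\nu-1}|\lambda|^n\,|y|^{1-m}.$$
Finally, $|\varphi^ny|^2=|\psi(f^n(x))|^2\lesssim h(f^n(x))$ and $|y|^2\lesssim h(x)$. Together with \eqref{eq-abdeg}, this proves the estimate for $n\ge\nu$. For $n<\nu$ it is trivial, since $h\ge1$.
\end{proof}

The next example shows that the exponent is optimal.

\begin{example}\label{ex-sharp}
Let $m\ge2$, and let $E$ be an elliptic curve with a non-torsion point $P\in E(K)$. The variety $X=E^m$ has the int-amplified endomorphism $[2]$. Let $f$ be given by the companion matrix of a Pisot number $\lambda$ of degree $m$. Then $X$ has type $(\lambda^2,0)$. Let $L$ be a non-zero linear form on $\R^m$, with coefficients in $\Z[\lambda]$, which is an eigenvector of this matrix for $\lambda$. For $v\in\Z^m\setminus\{0\}$, the point $x_v\coloneqq v\otimes P\in X(K)$ satisfies
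$$h(x_v)\asymp|v|^2,\qquad\limsup_{n\to\infty}h(f^n(x_v))/\lambda^{2n}\asymp L(v)^2.$$
Since $L(v)$ is a non-zero algebraic integer, taking its norm gives $|L(v)|\,|v|^{m-1}\gtrsim1$.

For $T\ge1$, the convex body $\{|v|\le T,\ |L(v)|\le T^{1-m}\}$ has volume $\asymp1$. Its first minimum is $\gtrsim1$ by the last inequality. By Minkowski's second theorem, a fixed multiple of it contains linearly independent vectors $v_1,\dots,v_m\in\Z^m$.

Let $S\subsetneq X$ be any closed subset; we may assume $0\in S$. By Faltings' theorem \cite{Fal94}, the set of $v$ with $x_v\in S$ is a finite union of cosets of subgroups. These have rank less than $m$, since a subgroup of finite index gives a dense subset of $X$. So the set lies in a finite number $j$ of affine hyperplanes, which cannot cover the grid $\{\sum a_iv_i\mid a_i=0,\dots,j\}$.

We thus find $v$ with $x_v\notin S$, $|v|\lesssim T$ and $|L(v)|\lesssim T^{1-m}$. The norm inequality forces $|v|\asymp T$. As $T\to\infty$, we obtain points $x\in X(K)\setminus S$ of unbounded height with
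$$\limsup_{n\to\infty}h(f^n(x))/\lambda^{2n}\lesssim h(x)^{1-m}.$$
\end{example}

\section{Proof of Main Theorem}

\begin{lemma}\label{lem-lower}
Let $X$ and $f$ be as in Main Theorem. Let $P$ be an $f$-periodic subvariety of type $(\delta,\ell)$ with $\delta>1$. For each $d$ there is a closed subset $S\subsetneq P$ such that
$$h(f^n(x))\gtrsim n^\ell\delta^nh(x)^{1-\dim P}\qquad(n\ge1,\ x\in P(d)\setminus S).$$
\end{lemma}

\begin{proof}
Since $h\circ f\lesssim h$, we may replace $f$ by a power. Let $P\xleftarrow{\sigma}P'\xrightarrow{\tau}W$ be given by Theorem \ref{thm-leading}. Then $1\le\dim W\le\dim P$. There is $d'$ such that every point of $P'$ over $P(d)\setminus\sigma(\Exc(\sigma))$ lies in $P'(d')$.

The assertion holds for $W$ and $d'$, with some closed subset $S_W\subsetneq W$. In the abelian case this is Proposition \ref{prop-abelian}. In the polarized case $\ell=0$, and the canonical height $\hat h$ of \cite{CS93} satisfies $h(f^n(w))\gtrsim\hat h(f^n(w))=\delta^n\hat h(w)$. By Northcott's theorem, $\hat h\ge1$ on $W(d')$ outside a finite set.

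Next, $h\asymp h\circ\sigma$ on $P'\setminus\Exc(\sigma)$. Indeed, $\sigma^*H$ is big on every subvariety not contained in $\Exc(\sigma)$. So $h\lesssim h\circ\sigma$ holds on a dense open subset of each such subvariety, and we use Noetherian induction.

Put $S\coloneqq\sigma(\Exc(\sigma)\cup\tau^{-1}(S_W))$. Let $x\in P(d)\setminus S$ and $x'\in\sigma^{-1}(x)$. The orbit of $x'$ avoids the totally invariant set $\Exc(\sigma)$. Hence
$$h(f^n(x))\asymp h(f^n(x'))\gtrsim h(f^n(\tau(x')))\gtrsim n^\ell\delta^n\,h(\tau(x'))^{1-\dim W}.$$
Since $h(\tau(x'))\lesssim h(x')\asymp h(x)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Main Theorem]
The upper bound is Lemma \ref{lem-upper}. Let $\mathcal S$ be the family of closed subsets $S\subseteq Z$ such that the lower bound in \eqref{eq-main} holds on $Z(d)\setminus S$ with some constant. It contains $Z$ and is closed under finite intersections. So it has a smallest member, which we call $Z_d$.

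If the lower bound holds at $f(x)$ with a constant $C$, then it holds at $x$ with a constant depending only on $C$. This is because $h(f(x))\lesssim h(x)$ and $1-\dim Z\le0$. Hence $Z\cap f^{-1}(Z_d)\in\mathcal S$, and minimality gives $f(Z_d)\subseteq Z_d$.

Suppose that $Z_d$ has type at least $(\delta,\ell)$. Then so does some component $P$ of its stable image $f^N(Z_d)$. Let $S$ be the union of the other components and of the closed subset of $P$ given by Lemma \ref{lem-lower}. The lower bound holds at the points of degree at most $d$ in $f^N(Z_d)\setminus S$. Therefore $Z_d\cap f^{-N}(S)$ belongs to $\mathcal S$. It is strictly smaller than $Z_d$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (1) follows from the lower bound in \eqref{eq-main}. A finite morphism to a projective space shows that $Z(d)$ is dense in a variety $Z$ for large $d$. So the lower bound holds at some point. Together with Lemma \ref{lem-upper}, this shows that Shibata's exponent $\ell_f$ equals $\ell$.

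For (2), let $Z$ be the orbit closure. If $\delta=1$, then Lemma \ref{lem-upper}, applied with every $\delta'>1$, gives $\alpha_f(x)=1$. If $\delta>1$, choose $d$ with $x\in Z(d)$. The point $x$ does not lie in the proper closed invariant subset $Z_d$, so \eqref{eq-main} applies.

For (3), repeated use of Main Theorem gives $f$-invariant closed subsets
$$X=X_0\supsetneq X_1\supsetneq\dots\supsetneq X_k$$
of strictly decreasing types $(\delta_i,\ell_i)$, with $\delta_k=1$. We have $\alpha_f=\delta_i$ on $X_i(d)\setminus X_{i+1}$ for $i<k$, and $\alpha_f=1$ on $X_k$. Thus each set $\{x\in X(d)\mid\alpha_f(x)\le t\}$ with $t\ge1$ equals some $X_i(d)$.
\end{proof}

\begin{remark}
The endomorphism $\I$ is used in an essential way in Theorems \ref{thm-nilpotent} and \ref{thm-cover} and in Lemma \ref{lem-face}. Our argument therefore does not prove Conjecture \ref{conj} on arbitrary projective varieties, and we do not know whether \eqref{eq-main} holds in that generality. It also gives no explicit dependence of $C$ on $d$.
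\end{remark}

\end{document}
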